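\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\cU}{\mathcal U}
\newcommand{\cN}{\mathcal N}
\newcommand{\sC}{\mathsf C}
\newcommand{\sR}{\mathsf R}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\dep}{\operatorname{dep}}

\begin{document}

\title{The Effective Temperature of Aging in Spherical $p$-Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Langevin dynamics of the pure spherical $p$-spin glass, $p\ge3$, after a quench to any positive temperature below the dynamical transition. We prove the modified fluctuation-dissipation relation predicted by Cugliandolo and Kurchan in 1993. At large times the response, viewed as a measure on the values of the correlation, has density $1$ above the plateau $q$ and constant density $(p-2)(1-q)/q$ below it. Thus the dynamics has an order parameter, and it exhibits exactly one step of Replica Symmetry Breaking. We also prove the predicted multiplicative law for the aging correlations, at the times that carry the response. No ansatz is assumed. The proof shows that the slow part of the dynamics moves on a tree in a Hilbert space, and then rules out response from side branches by counting them.
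\end{abstract}

\maketitle

\section{Introduction}

The order parameter of a mean field spin glass is a probability measure on $[0,1]$. In equilibrium it minimizes a free energy functional, and for spherical models Jagannath and Tobasco \cite{JT} showed how to bound its complexity through an obstacle problem. A glass, however, is observed out of equilibrium. Cugliandolo and Kurchan \cite{CK} predicted that a measure of the same kind governs the relaxation after a quench: its distribution function is the factor by which the fluctuation-dissipation theorem fails. This prediction underlies the notion of the \emph{effective temperature} of a glass \cite{CKP}. Here we prove it in the model for which it was made.

Fix $p\ge3$ and let $\xi(r)=\beta^2r^p$. Let $H_N$ be the centered Gaussian field on $S^{N-1}(\sqrt N)$ with covariance $N\xi(\sigma\cdot\sigma'/N)$. Let $\sigma_t$ be the diffusion on the sphere with generator $\Delta+\nabla H_N\cdot\nabla$, driven by the tangential part of $\sqrt2\,dB_t$, where $B$ is a Brownian motion in $\mathbb R^N$. We take $\sigma_0$ uniform and independent of $H_N$ and $B$. For fixed $s\le t$, as $N\to\infty$,
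\begin{equation}\label{eq:limit}
\frac{\sigma_t\cdot\sigma_s}N\to C(t,s),\qquad \frac{\sigma_t\cdot B_s}{\sqrt2N}\to\int_0^sR(t,u)\,du,\qquad \frac{H_N(\sigma_t)}N\to E(t)
\end{equation}
in probability. The \emph{correlation} $C$ is symmetric, and together with the \emph{response} $R$ it solves the equations of \cite{CHS,CK}: $C(s,s)=R(s,s)=1$ and, for $t>s$,
\begin{align}
\partial_tR(t,s)&=-z(t)R(t,s)+\int_s^t\Sigma(t,u)R(u,s)\,du,\label{eq:R}\\
\partial_tC(t,s)&=-z(t)C(t,s)+\int_0^t\Sigma(t,u)C(u,s)\,du+\int_0^s\xi'(C(t,u))R(s,u)\,du,\label{eq:C}
\end{align}
where
\[
\Sigma=\xi''(C)R,\qquad z=1+pE,\qquad E(t)=\int_0^t\xi'(C(t,u))R(t,u)\,du .
\]
The limit \eqref{eq:limit} was proved for a soft spherical constraint by Ben Arous, Dembo and Guionnet \cite{BDG2} (see \cite{DS} for the energy), and was transferred to the sphere by Sellke \cite{Sel}. The equations have a unique solution, and $0\le C\le1$, $R\ge0$ \cite[Proposition 1.1]{DGM}. Our time and temperature differ from those in these references by factors of two.

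Much less is known as $t\to\infty$. Aging was proved for $p=2$ in \cite{BDG1}, where the dynamics can be diagonalized. For $p\ge3$, Dembo, Guionnet and Mazza \cite{DGM} proved relaxation to equilibrium when $\beta$ is small. Ben Arous, Gheissari and Jagannath \cite{BGJ} bounded the energy, and Sellke \cite{Sel} showed that it reaches the predicted threshold in the limit $\beta\to\infty$. None of these works determines the response in the aging phase for $p\ge3$. The derivation in \cite{CK} starts from an ansatz about the time scales of the solution.

\subsection{The fluctuation-dissipation ratio}

The dynamical transition occurs at
\[
\beta_d^2=\frac{(p-1)^{p-1}}{p(p-2)^{p-2}}.
\]
For $\beta>\beta_d$, let $q$ be the largest root in $(0,1)$ of $\xi''(q)(1-q)^2=1$, and set
\[
m=\frac{(p-2)(1-q)}q\in(0,1),\qquad \mu=m\delta_0+(1-m)\delta_q,\qquad X(r)=\mu([0,r]).
\]
As in \cite{JT}, write $\phi_\mu(r)=\int_r^1X$. The following is our main result.

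\begin{thm}[Effective temperature]\label{thm:main}
Let $p\ge3$ and $\beta_d<\beta<\infty$. For every continuous $f$ on $[0,1]$,
\[
\lim_{t\to\infty}\int_0^tf(C(t,u))R(t,u)\,du=m\int_0^qf(r)\,dr+\int_q^1f(r)\,dr.
\]
Equivalently, $\int_0^tR(t,u)\one\{C(t,u)\ge r\}\,du\to\phi_\mu(r)$ uniformly on $[0,1]$.
\end{thm}

In equilibrium $R(t,u)\,du=d_uC(t,u)$, and the density would be $1$ throughout the range of $C$. The theorem says that the slow degrees of freedom respond as if they were at the single inverse temperature $m\beta<\beta$. Taking $f=1$ shows that the total susceptibility tends to $(p-1)(1-q)$. Taking $f=\xi'$ gives the threshold energy. This one moment is the easier part of the theorem, and it does not determine the others.

The second prediction of \cite{CK} is that $C(t,s)$ has the form $q\,h(s)/h(t)$ below the plateau, for some clock $h$. Eliminating the clock gives $C(t,v)C(v,u)=qC(t,u)$.

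\begin{thm}[Multiplicative law]\label{thm:mult}
Under the same hypotheses,
\[
\lim_{t\to\infty}\iint_{\{u,v\le t\,:\,C(t,u)\le C(t,v)<q\}}\big|C(t,v)C(v,u)-qC(t,u)\big|\,R(t,u)R(t,v)\,du\,dv=0.
\]
\end{thm}

\begin{rem}
Theorem \ref{thm:main} defines the ratio $X$ through its moments, as in \cite{FMPP}. If $C(t,\cdot)$ is increasing, it is the same as the parametric statement $\int_s^tR(t,u)\,du=\phi_\mu(C(t,s))+o(1)$. This monotonicity is usually taken for granted in physics. We neither assume it nor prove it.
\end{rem}

\subsection{An obstacle condition for the response}

In \cite{JT}, the equilibrium measure is characterized through the dual variable $\eta$, with $\eta''=\phi^{-2}$: one needs $\eta\ge\xi$, with equality on the support. The limiting response satisfies the same conditions one derivative higher.

\begin{cor}
Let $\phi=\phi_\mu$ be the limit in Theorem \ref{thm:main}, and let $\eta'(r)=\int_0^r\phi^{-2}$. Then $\eta'\ge\xi'$ on $[0,1)$, and $\{\eta'=\xi'\}=\operatorname{supp}\mu$.
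\end{cor}

\begin{proof}
For $r=qy\le q$ we have $\eta'(r)=\xi'(q)y/(p-1-(p-2)y)$. By the arithmetic-geometric mean inequality this is at least $\xi'(q)y^{p-1}$, with equality only at $y=0,1$. For $r>q$ we have $\eta''(r)=(1-r)^{-2}>\xi''(r)$.
\end{proof}

\subsection{Some remarks on the proof}

We realize $C$ as the Gram kernel of a path in a Hilbert space (Section \ref{sec:hilbert}). Since the total entropy production is finite, late times are in local equilibrium, and the slow part of the path then nearly maximizes the energy (Section \ref{sec:local}). Near-maximizers form a tree, and the response is determined once it is projected to the branch that leads to the present state (Section \ref{sec:tree}).

The difficulty is that the response might sit on side branches. For instance, the profile $\phi=(\xi'')^{-1/2}$ on $(0,q)$, which describes full Replica Symmetry Breaking in \cite{JT}, passes all the tests just described and gives the same energy. In Section \ref{sec:side} we show that response on side branches forces response on side branches of side branches, with only a constant loss. This produces more distinct states than the dynamics has time to visit.

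Several ingredients are borrowed. The bound on violations of the fluctuation-dissipation theorem by entropy production is due to Cugliandolo, Dean and Kurchan \cite{CDK}. Expansions over trees are standard for message passing algorithms \cite{BLM}. Our projections $P_s$ encode the cloning experiment of \cite{BBM}. Lemma \ref{lem:rays}(i) is a Hilbert space form, with a remainder, of the algorithmic threshold $\int\sqrt{\xi''}$ of Subag \cite{Sub} and Huang and Sellke \cite{HS}. That threshold was first used to identify the energy of Langevin dynamics in \cite{Sel}.

\subsection{Some open questions}

\begin{quest}
Is $C(t,\cdot)$ increasing? What is the clock $h$?
\end{quest}

\begin{quest}
Which measure, if any, replaces $\mu$ for mixed models? Our proof uses homogeneity, and the picture is expected to be different without it \cite{FFR,LCLR}.
\end{quest}

\section{A Hilbert space representation}\label{sec:hilbert}

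From now on $\beta>\beta_d$, $n=p-1$ and $k=p-2$. The constants $K,c>0$ depend only on $p$ and $\beta$, and may change from line to line.

By \eqref{eq:R}, the solution of $f'(t)+z(t)f(t)-\int_s^t\Sigma(t,u)f(u)\,du=\varphi(t)$ on $[s,\infty)$ is $f(t)=R(t,s)f(s)+\int_s^tR(t,v)\varphi(v)\,dv$. This has three consequences. First, $R(t,u)\ge R(t,s)R(s,u)$ for $u\le s\le t$. Second,
\begin{equation}\label{eq:one}
1=R(t,s)+\int_s^tR(t,v)\Big(z(v)-\int_s^v\Sigma(v,u)\,du\Big)dv.
\end{equation}
Third, if $F(t)=\int_T^tR(t,u)\Psi(u)\,du$ with $\Psi$ bounded, and $T\le s\le t$, then
\begin{equation}\label{eq:restart}
F(t)=R(t,s)F(s)+\int_s^tR(t,v)\Big(\Psi(v)+\int_T^s\Sigma(v,u)F(u)\,du\Big)dv.
\end{equation}

Let $\Omega$ be the set of finite rooted planar trees in which each internal vertex has $n$ children and each leaf carries a real label. For each shape, put Lebesgue measure on the labels. Since $\Omega=\mathbb R\sqcup\Omega^n$, we have $L^2(\Omega)=L^2(\mathbb R)\oplus L^2(\Omega)^{\otimes n}$. Let $\max\omega$ be the largest label of $\omega$, and let $\dep\omega$ be the depth of the leaf that carries it. Let $P_s$ be multiplication by $\one\{\max\omega\le s\}$. It is strongly continuous in $s$, and $P_s(f^{\otimes n})=(P_sf)^{\otimes n}$. Define $b_t\in L^2(\mathbb R)$ by
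\[
b_t=R(t,0)\one_{[-1,0)}+\sqrt2R(t,\cdot)\one_{[0,t]}.
\]

\begin{lem}\label{lem:rep}
There are non-negative $\psi_t\in L^2(\Omega)$ with $\ip{\psi_t}{\psi_s}=C(t,s)$, $P_t\psi_t=\psi_t$, $P_{-1}\psi_t=0$, and
\begin{equation}\label{eq:psi}
\psi_t=b_t+\sqrt{\xi'(1)}\int_0^tR(t,u)\psi_u^{\otimes n}\,du.
\end{equation}
Moreover $1\le z\le K$, $\|\psi_t-\psi_s\|^2\le K|t-s|$, and $R\le KC$.
\end{lem}

\begin{proof}
Let
\[
G(t,s)=\ip{b_t}{b_s}+\int_0^t\int_0^sR(t,u)\xi'(C(u,v))R(s,v)\,dv\,du.
\]
Regard \eqref{eq:C} as a linear equation, with $z$, $\Sigma$ and the last term given. By \eqref{eq:R}, $G$ solves it, and $\frac d{dt}G(t,t)$ equals $2$ plus twice its right side at $s=t$. The same holds for $C$, by the definition of $z$. As $G(0,0)=1$, Gronwall's inequality gives $G=C$.

The Picard iterates for \eqref{eq:psi}, started from $0$, increase pointwise, and their Gram kernels are at most $G=C$. They therefore converge. The Gram kernel of the limit solves the same Volterra equation as $C$, so it equals $C$. The support properties pass to the limit.

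Now $E(t)=\sqrt{\xi'(1)}\ip{\psi_t}{\psi_t^{\otimes n}}\le K$. Hence $C(t,s)$ and $R(t,s)$ are at least $e^{-K(t-s)}$, which gives the continuity estimate. Finally, $C(t,s)\ge\ip{b_t}{b_s}\ge R(t,s)\|b_s\|^2\ge cR(t,s)$.
\end{proof}

For a unit vector $e\ge0$, define $A_e(\omega)=\|P_{\max\omega}e\|^2$. Under the probability density $e^2$ it is uniform on $[0,1]$. On $\Omega^n$ it is the maximum of its values on the $n$ factors, so under $(e^{\otimes n})^2$ it has density $na^k$. For $0<\kappa\le1$, we call $e$ a \emph{$\kappa$-ray} if
\[
\big\|e^{\otimes n}-\sqrt nA_e^{k/2}e\big\|\le\kappa.
\]
Applying $P_s$ shows that $P_se/\|P_se\|$ then satisfies the same bound with $\kappa\|P_se\|^{-n}$.

\begin{lem}\label{lem:rays}
\textup{(i)} Every unit vector $e\ge0$ satisfies
\[
\big\|e^{\otimes n}-\sqrt nA_e^{k/2}e\big\|^2\le2\sqrt n\Big(\frac{2\sqrt n}p-\ip e{e^{\otimes n}}\Big).
\]
In the remaining parts, $e$ and $f$ are $\kappa$-rays.

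\textup{(ii)} For all $v,s$, we have $\int_0^vR(v,u)\ip{\psi_u}{(1-P_s)e}^n\,du\le K\ip{\psi_v}{(1-P_s)e}+K\kappa$.

\textup{(iii)} For $s\le u$ and integers $j\ge1$, we have $\ip{(1-P_s)\psi_u}e\le2(j\kappa)^{1/n}+(K(u-s))^j/j!$.

\textup{(iv)} If $\ip ef>\sqrt\kappa$, there is $s$ such that
\[
\ip{P_se}f\ge\ip ef-\sqrt\kappa\qquad\text{and}\qquad(\|P_se\|\|P_sf\|)^k-\ip{P_se}f^k\le3\sqrt\kappa.
\]
\end{lem}

\begin{proof}
(i) Let $w=n^{1/4}A_e^{k/4}\le n^{1/4}$. Then $\|we\|^2=\|w^{-1}e^{\otimes n}\|^2=2\sqrt n/p$. Expand $\|w^{-1}e^{\otimes n}-we\|^2$.

(ii) Pair \eqref{eq:psi} with $(1-P_s)e^{\otimes n}$, which is pointwise at least $((1-P_s)e)^{\otimes n}$, and use the definition of a ray.

(iii) Fix $\theta>0$ and let $\alpha_j=\|\one\{\dep<j,A_e\ge\theta\}e\|$. By choosing the factor that contains the largest label, we see that $\alpha_j$ is also the norm of $n^{-1/2}A_e^{-k/2}e^{\otimes n}$ on $\{\dep<j+1,A_e\ge\theta\}$. Hence $\alpha_{j+1}\le\alpha_j+\kappa\theta^{-k/2}$, and $\alpha_0=0$. Taking $\theta=(j\kappa)^{2/n}$ gives $\|\one\{\dep<j\}e\|\le2(j\kappa)^{1/n}$.

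On the other hand, let $N_j(u)=\|\one\{\dep\ge j\}(1-P_s)\psi_u\|$. By \eqref{eq:psi} and $R\le K$, we have $N_j(u)\le K\int_{s\vee0}^uN_{j-1}$. So $N_j(u)\le(K(u-s))^j/j!$.

(iv) The function $o(s)=\ip{P_se}f$ is continuous and non-decreasing, and $\ip{e^{\otimes n}}{f^{\otimes n}}=n\int o^k\,do$. By the definition of a ray,
\[
n\int\big((\|P_se\|\|P_sf\|)^k-o(s)^k\big)\,do(s)\le3\kappa.
\]
The integrand is non-negative. Restrict the integral to the last $\sqrt\kappa$ of the mass of $do$.
\end{proof}

\section{Proof of local equilibrium}\label{sec:local}

Let $\chi(t,s)=\int_s^tR(t,u)\,du$. We start from the following form of the bound of \cite{CDK}, which is proved in the Appendix.

\begin{lem}\label{lem:entropy}
There is a bounded non-increasing function $S$ such that, for $s\le t$,
\[
|1-C(t,s)-\chi(t,s)|+|z(t)-z(s)|\le K\sqrt{(t-s)(S(s)-S(t))}.
\]
\end{lem}

Call a time $t$ \emph{$\epsilon$-quiet} if $t\ge1/\epsilon$ and $S(t-1/\epsilon)-S(t)\le\epsilon^3$. For each $\epsilon$, all large times are $\epsilon$-quiet. At most $K\epsilon^{-3}$ disjoint intervals can each carry a drop of $\epsilon^3$, so
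\begin{equation}\label{eq:cover}
\text{the times that are not $\epsilon$-quiet are covered by $K\epsilon^{-4}$ unit intervals.}
\end{equation}
We write $\approx$, $\lesssim$, $\gtrsim$ for relations that hold up to an \emph{additive} error $O(\epsilon^c)$. For vectors, the error is measured in norm.

Let $g(r)=(1-r)^{-1}-\xi'(r)$ and $z_*=\xi'(1)+g(q)$. The function $\xi''(r)(1-r)^2$ is unimodal, peaks at $k/p$, and equals $\beta^2/\beta_d^2>1$ at $k/n$. So $q$ is a simple root, $q>k/n$, and $n(1-q)<1$. It follows that $g$ rises, falls and rises again, and that $g(q)<g(0)$. Thus $q$ is the unique minimizer of $g$ on $[0,1)$, and $g''(q)>0$.

\begin{prop}[Local equilibrium]\label{prop:local}
There is $b>0$ such that the following hold for small $\epsilon$ and every $\epsilon$-quiet $t$, where $L=\epsilon^{-b}$ and $e_t=P_{t-L}\psi_t/\|P_{t-L}\psi_t\|$.
\begin{enumerate}
\item[(a)] $z(t)\approx z_*$, $\|P_{t-L}\psi_t\|^2\approx q$, and $e_t$ is an $O(\epsilon^c)$-ray.
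\item[(b)] $\chi(t,t-L)\approx\chi(t,t-L/2)\approx1-q$ and $R(t,t-L)\approx0$. Also $C(t,u)\approx1-\chi(t,u)$ for $u\in[t-L,t]$.
\item[(c)] $\ip{\psi_u}{e_t}\approx\sqrt q$ for $u\in[t-L,t]$, and $P_{t-L}\psi_u\approx\sqrt q\,e_t$ for $u\in[t-L/2,t]$.
\item[(d)] If $v$ is $\epsilon$-quiet and $0\le f\le e_v$, then $\ip{\psi_t}f\approx\sqrt q\ip{e_t}f$.
\end{enumerate}
\end{prop}

\begin{proof}
In Steps 1--4 all time arguments of $C$, $R$ and $\chi$ lie in $[t-1/\epsilon,t]$.

\emph{Step 1: a comparison principle.} Let $\Theta(y)=\xi'(1)-\xi'((1-y)_+)$. By Lemma \ref{lem:entropy}, $\chi=1-C+O(\epsilon)\le1+K\epsilon$. Hence \eqref{eq:R} gives
\begin{equation}\label{eq:chi}
\partial_u\chi(u,s)=1-z(t)\chi(u,s)+\int_s^u\Theta'(\chi(u,v))R(u,v)\chi(v,s)\,dv+O(\epsilon).
\end{equation}
For an increasing $C^1$ function $Y$ with $Y(0)=0$, put
\[
\cN_zY(\tau)=Y'(\tau)-1+zY(\tau)-\int_0^\tau\Theta(Y(\tau-v))Y'(v)\,dv.
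\]
We claim that if $\cN_{z(t)}Y<-K\epsilon$ on $[0,\tau_0]$, then $\chi(u,s)\ge Y(u-s)$ whenever $u-s\le\tau_0$. The inequality is strict for small positive lags. At the smallest positive lag where equality occurs, $\partial_u\chi(u,s)\le Y'(u-s)$. There the integral in \eqref{eq:chi} is at least
\[
\int_s^u\Theta'(\chi(u,v))R(u,v)Y(v-s)\,dv=\int_s^u\Theta(\chi(u,v))Y'(v-s)\,dv\ge\int_s^u\Theta(Y(u-v))Y'(v-s)\,dv,
\]
which is a contradiction. The claim also holds with the inequalities reversed, that is, when $\cN_{z(t)}Y>K\epsilon$.

\emph{Step 2: subsolutions.} Let $\Gamma_z(y)=1-zy+y\Theta(y)$. Let $\hat q\in[q,1)$ be such that $\hat z=\xi'(1)+g(\hat q)\le K$. Then
\begin{equation}\label{eq:Gamma}
\Gamma_{\hat z}(y)\ge c(1-y-\hat q)^2\qquad\text{for }0\le y\le1-\hat q,
\end{equation}
because $\Gamma_{\hat z}(y)=y(g(1-y)-g(\hat q))$ for $0<y\le1$. If $\hat q=q$, then \eqref{eq:Gamma} holds on an interval $[0,y_1]$ with $1<y_1<2$. For $0<a\le1/2$ and small $\nu\ge0$, put $w=1+\tau$ and
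\[
Y=(1-\hat q)(1-w^{-a})+\nu(w^a-1),\qquad W=(1-\hat q)w^{-a}+\nu w^a.
\]
Then $Y'=aW/w\le KaW^2$, and
\[
\int_0^\tau(Y(\tau)-Y(\tau-v))Y'(v)\,dv\le2\sup_{[\tau/2,\tau]}Y'\cdot\int_0^\tau vY'(v)\,dv\le Ka^2W^2.
\]
Therefore $\cN_zY\le KaW^2-\Gamma_z(Y)$. Fix $a$ small. For $\nu=0$ we get $\cN_{\hat z}Y<0$.

Next take $\hat q=q$ and $\nu=3\epsilon^a$. Since $(1-Y-q)^2\ge W^2/2-3\nu$, we have
\[
\cN_{z(t)}Y\le-cW^2+K\nu-(z_*-z(t))Y\qquad\text{while }Y\le y_1.
\]
Note that $Y+W\ge1-q$. If $z_*-z(t)$ exceeded a large multiple of $\nu$, the right side would be at most $-\nu$. As $Y$ reaches $y_1$ before time $1/\epsilon$, Step 1 would contradict $\chi\le1+K\epsilon$. Hence $z(t)\ge z_*-K\epsilon^a$. From now on $\hat z=\max(z(t),z_*)$, and this defines $\hat q$.

\emph{Step 3: the stationary solution.} G\"otze and Sj\"ogren \cite{GS} proved that if $\alpha>0$ and $F$ is a polynomial with non-negative coefficients, then the equation $\alpha\varphi'+\varphi+F(\varphi)*\varphi'=0$, $\varphi(0)=1$, has a unique solution, and this solution is completely monotone. Take $\alpha=1-\hat q$ and $F(\varphi)=\alpha(\xi'(\hat q+\alpha\varphi)-\xi'(\hat q))$. Set $\sC=\hat q+\alpha\varphi$ and $\sR=-\sC'$. Then $\cN_{\hat z}(1-\sC)=0$, the function $\sR$ is positive and decreasing, and
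\begin{equation}\label{eq:stat}
\sR'=-\hat z\sR+(\xi''(\sC)\sR)*\sR,\qquad\sR(0)=1.
\end{equation}
The argument of Step 1 applies to $1-\sC$ with no error term. With the subsolution for $\nu=0$, it gives
\begin{equation}\label{eq:decay}
0\le\sC(\tau)-\hat q\le(1+\tau)^{-a}.
\end{equation}

Let $\rho=\epsilon^{a/100}$ and $\theta=\epsilon^{a/2}$, and define $L_0$ by $\sR(L_0)=\rho$. Then $1\le L_0\le1/\rho$, and $\sR\ge c\rho$ on $[0,L_0+1]$. Splitting $\int_{L_0}^\infty\sR$ at $L_0+\rho^{-1/2}$ shows that $\sC(L_0)\approx\hat q$.

The functions $Y_\pm(\tau)=1-\sC((1\pm\theta)\tau)$ satisfy $\cN_{z(t)}Y_\pm=\pm\theta\sR((1\pm\theta)\tau)+O(\epsilon^a)$. Step 1 then gives the first of the estimates
\begin{equation}\label{eq:close}
C(u,s)=(1+O(\theta/\rho))\sC(u-s),\qquad R(u,s)=(1+O(\theta/\rho^2))\sR(u-s)\qquad(u-s\le L_0).
\end{equation}
For the second, we use the series of \cite{GM}, obtained by iterating \eqref{eq:R}: $R(u,s)=e^{-\int_s^uz}\sum_j\Lambda_j$. Here $\Lambda_0=1$, each $\Lambda_j$ is a sum of integrals of products of $j$ values of $\xi''(C)$ on $[s,u]^2$, and $\Lambda_j\le(K(u-s))^{2j}/(2j)!$. The function $\sR$ has the same expansion. Compare the terms with $j\le K/\rho$; the others sum to at most $e^{-1/\rho}$.

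\emph{Step 4: the projected path.} Fix $s\in[t-L_0,t]$. For $u,u'\in[s,t]$, let $\Delta(u,u')=\ip{(1-P_s)\psi_u}{\psi_{u'}}$. By \eqref{eq:psi}, $\Delta=\mathcal T\Delta$, where
\[
\mathcal T\Delta(u,u')=2\int_s^{u\wedge u'}\!R(u,v)R(u',v)\,dv+\int_s^u\!\int_s^{u'}\!R(u,v)R(u',v')\big[\xi'(C)-\xi'((C-\Delta)_+)\big](v,v')\,dv'dv.
\]
Let $\mathcal T_0$ be the same map built from $(\sC,\sR)$. A computation given in the Appendix shows that it fixes
\begin{equation}\label{eq:clone}
\Delta_0(u,u')=\sC(|u-u'|)-\sC(u+u'-2s).
\end{equation}
Both maps are increasing and concave on non-negative functions. Since $\sC\ge q$, \eqref{eq:close} gives $\mathcal T=(1+O(\theta/\rho^2))\mathcal T_0$ pointwise on such functions. Also $\mathcal T_0(0)\ge2\rho^2(u\wedge u'-s)\ge\rho^2\Delta_0$. By concavity, $(1\pm K\theta/\rho^4)\Delta_0$ are a supersolution and a subsolution for $\mathcal T$. By Gronwall's inequality, $\Delta$ lies between them. Thus
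\begin{equation}\label{eq:proj}
\ip{P_s\psi_u}{\psi_{u'}}\approx\sC(u+u'-2s).
\end{equation}

\emph{Step 5: the energy.} Let $f=P_{t-L_0}\psi_t$. By \eqref{eq:proj}, $\ip{\psi_u}f\approx\hat q$ for $u\in[t-L_0,t]$, while $\ip{\psi_u}f=C(t,u)$ for earlier $u$. By \eqref{eq:psi} and \eqref{eq:close},
\begin{align*}
\sqrt{\xi'(1)}\ip f{f^{\otimes n}}&=\int_0^tR(t,u)\xi'(\ip{\psi_u}f)\,du\approx\frac{\hat z-1}p-\big[\xi(1)-\xi(\hat q)-(1-\hat q)\xi'(\hat q)\big]\\
&=\frac{2\hat q}p\sqrt{\xi''(\hat q)}+\frac{\hat q}{p(1-\hat q)}\Big(1-(1-\hat q)\sqrt{\xi''(\hat q)}\Big)^2.
\end{align*}
Since $\|f\|^2\approx\hat q$, Lemma \ref{lem:rays}(i) bounds the left side by the first term in the last line, up to $O(\epsilon^c)$. So both the second term and the remainder in that lemma are $O(\epsilon^c)$. Hence $\hat q\approx q$, $z(t)\approx z_*$, and $f/\|f\|$ is an $\epsilon^{c_0}$-ray for some $c_0>0$.

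\emph{Step 6: the choice of $L$.} Let $\widehat\sR$ be the Laplace transform of $\sR$. For $0<\lambda\le1$, put $d=\widehat\sR(0)-\widehat\sR(\lambda)\lesssim\lambda L_0$. From \eqref{eq:stat}, $\sC\ge\hat q$ and $\widehat\sR(0)=1-\hat q$, we get
\[
\lambda\le d\Big(\frac1{\widehat\sR(0)\widehat\sR(\lambda)}-\xi''(\hat q)\Big)\le K(\lambda L_0+\epsilon^c)^2.
\]
Taking $\lambda$ to be a small multiple of $L_0^{-2}$ gives $L_0\ge c\epsilon^{-c}$. Choose $b<c_0/2$ so small that $L\le L_0$. Then $e_t$ is a normalized projection of $f$, hence a $K\epsilon^{c_0}$-ray. Parts (a)--(c) follow from \eqref{eq:decay}, \eqref{eq:close}, \eqref{eq:proj} and $\sR(L)\le1/L$. Part (d) follows from Lemma \ref{lem:rays}(iii) with $s=t-L$ and $j$ a large multiple of $L$.
\end{proof}

By (c) and (d), for $\epsilon$-quiet times $u\le v$,
\begin{equation}\label{eq:nearfar}
e_u\approx e_v\ \text{ if }u\ge v-L,\qquad C(v,u)\approx q\ip{e_v}{e_u}\ \text{ if }u\le v-L.
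\end{equation}
For $u\le t-L$ we have $C(t,u)\le\ip{\psi_u}{e_t}$. So (a) and Lemma \ref{lem:rays}(iii), with $s=-1$, show that for every $T$,
\begin{equation}\label{eq:forget}
z(t)\to z_*\qquad\text{and}\qquad\sup_{u\le T}\big(C(t,u)+R(t,u)\big)\to0\qquad\text{as }t\to\infty.
\end{equation}

\section{Proof of the tree structure}\label{sec:tree}

In this section and the next, we fix a bounded interval $J=[T_0,T_1]$ and assume that
\begin{equation}\label{eq:boot}
z(v)-\int_{T_0}^v\Sigma(v,u)\,du\ge1\qquad\text{for all }v\in J.
\end{equation}
This assumption is verified in Section \ref{sec:end}. By \eqref{eq:one}, it implies that $\chi(v,T_0)\le1$ on $J$. No constant will depend on $J$.

Let $\delta$ be small, let $\ell=\delta^5$, and let $\epsilon\le\delta^A$. We will meet finitely many errors of the form $O(\epsilon^c\delta^{-K})$. The constant $A$ is chosen so large that each of them is $O(\epsilon^{c/2})$. Thus the relations $\approx$ and $\lesssim$ survive multiplication by $\delta^{-K}$. From now on, quiet means $\epsilon$-quiet.

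A \emph{chart} is specified by a quiet time $t_0\in J$, its center, and a number $h_0\in[1,\ell^{-4}]$. Its domain is
\[
\cU=\{u\in J:\ u\text{ is quiet and }\ip{e_u}{e_{t_0}}\ge\ell^{10p}\}.
\]
Choose $s_0$ with $\|P_{s_0}e_{t_0}\|=\ell^{10p}/2$. For $u,v\in\cU$, define
\[
h(u)=h_0\frac{\|P_{s_0}e_{t_0}\|}{\|P_{s_0}e_u\|},\qquad y_u=h(u)e_u,\qquad D(u,v)=\ip{y_u}{y_v}^{-k/2},\qquad D(u)=D(u,u)=h(u)^{-k}.
\]
The next lemma says that the paths $s\mapsto P_sy_u$ form a tree with orthogonal branches. The \emph{level} $D(u,v)$ records where two paths separate. Larger levels are closer to the root.

\begin{lem}\label{lem:tree}
On $\cU$, the functions $h$ and $D$ take values in $[\delta^K,\delta^{-K}]$, and
\begin{gather}
\ip{P_sy_u}{y_v}\approx\min\big(\|P_sy_u\|^2,\ip{y_u}{y_v}\big)\quad\text{for all }s,\label{eq:tree}\\
D(u,w)\lesssim\max(D(u,v),D(v,w)).\label{eq:ultra}
\end{gather}
\end{lem}

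\begin{proof}
Consider two quiet times with $\ip{e_u}{e_v}\ge\delta^K$. By Lemma \ref{lem:rays}(iv), there are $s_{uv}$ and a factor $\alpha\in[\delta^K,\delta^{-K}]$ such that $P_{s_{uv}}e_u\approx\alpha P_{s_{uv}}e_v$ and $\ip{P_{s_{uv}}e_u}{e_v}\approx\ip{e_u}{e_v}$.

Apply this first with $v=t_0$. Then $s_{ut_0}\ge s_0$, so $h$ is bounded as claimed and $P_{s_0}y_u\approx P_{s_0}y_{t_0}$. Therefore any $u,v\in\cU$ have overlap at least $\delta^K$. Projecting by $P_{s_0\wedge s_{uv}}$ identifies their factor, and gives $P_{s_{uv}}y_u\approx P_{s_{uv}}y_v$. Now \eqref{eq:tree} follows by considering $s\le s_{uv}$ and $s\ge s_{uv}$ separately.

For $s=s_{uv}\wedge s_{vw}$ we have $\ip{y_u}{y_w}\ge\ip{P_sy_u}{P_sy_w}\approx\|P_sy_v\|^2$. The last quantity is $\approx\ip{y_u}{y_v}$ or $\approx\ip{y_v}{y_w}$. This is \eqref{eq:ultra}.
\end{proof}

In particular $D(u)\lesssim D(u,v)$, and $e_u\approx e_v$ implies $y_u\approx y_v$. For $t\in\cU$ and $D(t)\le x\le2$, let
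\[
e_t^{[x]}=(1-P_s)e_t,\qquad\text{where }\|P_sy_t\|^{-k}=x.
\]
This is the part of $e_t$ beyond level $x$. By \eqref{eq:tree} and Proposition \ref{prop:local}(d), for $u\in\cU$,
\begin{equation}\label{eq:tail}
q^{-1/2}\ip{\psi_u}{e_t^{[x]}}\approx\ip{e_u}{e_t^{[x]}}\approx\frac{\big(D(t,u)^{-2/k}-x^{-2/k}\big)_+}{h(t)h(u)}.
\end{equation}

For $v\in\cU$, we reweight the slow part of the response by setting
\[
\pi_v(du)=\frac{h(v)}{(1-q)h(u)^n}R(v,u)\,du\qquad\text{on }\cU\cap[T_0,v-L].
\]
Note that $\ip{e_u}{e_v}^k=D(u)D(v)/D(u,v)^2$. So \eqref{eq:nearfar} and $\xi''(q)(1-q)^2=1$ give, in total variation on this set,
\begin{equation}\label{eq:Sigma}
(1-q)h(v)\Sigma(v,u)\,du\approx\frac{D(v)}{D(v,u)^2}h(u)\,\pi_v(du).
\end{equation}

\begin{lem}\label{lem:level}
For $v\in\cU$ and every interval $I\subset[0,2]$,
\[
\pi_v\{u:D(v,u)\in I\}\lesssim\big|I\cap[D(v),\infty)\big|.
\]
\end{lem}

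\begin{proof}
Let $\theta$ be a sufficiently small power of $\epsilon$. For $a\in[\delta^K,1]$, put
\[
f_a=\theta^{-1}\one\{a-\theta<A_{e_v}\le a\}e_v,\qquad\varphi_a(u)=q^{-1/2}\ip{\psi_u}{f_a}\ge0.
\]
Then $\ip{e_v}{f_a}=1$. On the support of $f_{a_1}\otimes\dots\otimes f_{a_n}$, the function $A_{e_v}$ is within $\theta$ of $\max a_i$. Since $e_v$ is a ray, its inner product with this tensor is $\approx n^{-1/2}(\max a_i)^{-k/2}$. Now pair the tensor with \eqref{eq:psi} at time $v$. By Proposition \ref{prop:local}, $\varphi_a\approx1$ on $[v-L/2,v]$, and this interval has response $\approx1-q$. Subtracting its contribution,
\begin{equation}\label{eq:multi}
\frac1{1-q}\int_0^{v-L/2}R(v,u)\prod_{i=1}^n\varphi_{a_i}(u)\,du\approx(\max a_i)^{-k/2}-1.
\end{equation}

For $x\ge D(v)$, let $a(x)=(D(v)/x)^{2/k}$. By \eqref{eq:tree} and Proposition \ref{prop:local}(d), a time $u\in\cU$ satisfies
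\[
\varphi_{a(x)}(u)\approx h(v)/h(u)\ \text{ if }D(v,u)\le x,\qquad\varphi_{a(x)+\theta}(u)\approx0\ \text{ if }D(v,u)\ge x,
\]
the latter when $a(x)+\theta\le1$. These errors can be integrated, because $\chi(v,T_0)\le1$. Take all $a_i=a(x)$ in \eqref{eq:multi} and multiply by $D(v)$. This gives $\pi_v\{D(v,\cdot)\le x\}\lesssim x-D(v)$, which proves the lemma when the left endpoint of $I$ is $\lesssim D(v)$.

Otherwise let $I=[x,x']$, $a=a(x')$ and $a'=a(x)+\theta\le1$. The function
\[
\varphi_a^n-n\varphi_a\varphi_{a'}^{n-1}+(n-1)\varphi_{a'}^n
\]
is non-negative at all times, by the arithmetic-geometric mean inequality. It is $\approx(h(v)/h(u))^n$ when $u\in\cU$ and $D(v,u)\in I$. Its integral in the sense of \eqref{eq:multi} is $\approx a^{-k/2}-a'^{-k/2}\approx(x'-x)/D(v)$.
\end{proof}

\section{Proof that side branches carry no response}\label{sec:side}

In a chart, let $\gap(t,u)=(D(t,u)-D(u))_+$. It measures how far $y_u$ is from the path that leads to $y_t$. Call a pair $(t,x)$ \emph{admissible} if $t\in\cU$, $h(t)\le\ell^{-4}$ and $D(t)+\ell\le x\le1$. For such a pair, set
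\[
M(t,x)=\frac1\ell\int_{\{x\le D(t,u)\le x+\ell\}}\gap(t,u)\,\pi_t(du).
\]
An admissible pair $(t_0,x_0)$, where $t_0$ is the center of the chart, is \emph{shielded} if
\[
\ip{\psi_w}{e_{t_0}^{[x_0+3\ell]}}\le\ell^{10p}\qquad\text{for every }w\in J\text{ that is not quiet}.
\]
By Proposition \ref{prop:local}(d), this inner product is then at most $2\ell^{10p}$ for all $w\in J\setminus\cU$.

\begin{prop}[No side branches]\label{prop:side}
There are $\delta_0,A>0$ such that, if \eqref{eq:boot} holds, $\delta\le\delta_0$ and $\epsilon\le\delta^A$, then every shielded pair in every chart satisfies $M(t_0,x_0)<\delta$.
\end{prop}

The proof rests on the following lemma, which we prove at the end of the section.

\begin{lem}\label{lem:branch}
Let $(t_0,x_0)$ be shielded. Let $(t,x)$ be admissible, with $x\le x_0$, $D(t_0,t)\le x_0+3\ell/2$ and $M(t,x)\ge M\ge\delta^2$. Then there are at least $\epsilon^{-c_1}$ admissible pairs $(u,x')$, called its children, such that
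\[
M(u,x')\ge M/10,\qquad x'\le x-10\ell,\qquad D(t,u)\le x+\ell,
\]
and $D(u,u')\gtrsim x$ for any two of them. The constant $c_1>0$ depends only on $p$ and $\beta$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:side}]
Fix an integer $i>10/c_1$, let $Q=6\cdot10^i$, and take $\delta_0$ small in terms of $Q$. Suppose that a shielded pair has $M(t_0,x_0)\ge\delta$. We will find another such pair for the parameters
\[
\delta'=\delta/Q,\qquad\epsilon'=\epsilon^2\le\delta'^A.
\]
Iterating, $J$ would contain $\epsilon^{2^j}$-quiet times for every $j$. This is impossible, since $J$ is bounded. Primes will mark the objects that belong to $(\delta',\epsilon')$.

Apply Lemma \ref{lem:branch} for $i$ generations. This is allowed: by \eqref{eq:ultra}, every descendant $u$ of a pair $(t,x)$ has $D(t,u)\lesssim x+\ell$. We obtain at least $\epsilon^{-10}$ admissible pairs $(t,x)$ with $M(t,x)\ge10^{-i}\delta$. Any two of them, $(t,x)$ and $(\bar t,\bar x)$, satisfy $D(t,\bar t)\ge x+9\ell$, again by \eqref{eq:ultra}. By \eqref{eq:tail} and positivity, the vectors $e_t^{[x+5\ell]}$ have pairwise inner products $\approx0$.

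Let $\vartheta=\ell'^{10p}/4$. By the Cauchy--Schwarz inequality, a unit vector has inner product at least $\vartheta$ with at most $2/\vartheta^2$ of these vectors. By \eqref{eq:cover} and Lemma \ref{lem:rep}, the set $\{\psi_w:w\text{ is not $\epsilon'$-quiet}\}$ has a $\vartheta$-net of size $K\epsilon^{-8}\vartheta^{-2}$. Hence one of our pairs satisfies
\begin{equation}\label{eq:newshield}
\ip{\psi_w}{e_t^{[x+5\ell]}}\le\ell'^{10p}/2\qquad\text{for every $w$ that is not $\epsilon'$-quiet}.
\end{equation}

It remains to pass to a chart centered at this $t$. The times with $h(u)>\ell^{-4}$ have $\pi_t$-mass at most $K\ell^4$, and we discard them. By \eqref{eq:tail} and \eqref{eq:newshield}, every remaining $u\in\cU$ with $D(t,u)\le x+\ell$ is $\epsilon'$-quiet, and so is $t$. For such $u$, Proposition \ref{prop:local} at both precisions gives $e'_u\approx e_u$ and $\chi(u,u-L')\approx\chi(u,u-L)$. These times lie in the new chart with center $t$ and $h'(t)=h(t)$, since their overlap with $e_t$ is at least $c\ell^8$. The relation \eqref{eq:tree} determines $h(u)/h(t)$ up to $\approx$, so $h'\approx h$ and $D'\approx D$ on them. Therefore
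\[
\int_{\{x-\ell/2\le D'(t,u)\le x+3\ell/2\}}\gap'(t,u)\,\pi'_t(du)\ge\tfrac12\,10^{-i}\delta\ell.
\]
Cover this range of levels by at most $3\ell/\ell'$ intervals of length $\ell'$. We find $x'\in[x-\ell/2,x+3\ell/2]$ with $M'(t,x')\ge\delta'$. The pair $(t,x')$ is admissible. Finally, $(e'_t)^{[x'+3\ell']}\le2e_t^{[x+5\ell]}$ pointwise, so it is shielded by \eqref{eq:newshield}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:branch}]
We apply a maximum principle to the response received from the side branches at level $x$. Let
\[
Z=\{u\in\cU:x\le D(t,u)\le x+\ell\},\qquad\gamma(u)=(x-D(u))_+,\qquad\Psi=\frac{\one_Z\,\gamma}{(1-q)h^n}.
\]
Set $F(v)=\int_{T_0}^vR(v,u)\Psi(u)\,du$ on $J$, and $\Phi=hF$ on $\cU$. Both $\Psi$ and $F$ are at most $K$. Put $\lambda=\ell^6$.

\emph{Step 1: distant times.} We claim that
\begin{equation}\label{eq:distant}
F(v)\le\lambda\qquad\text{unless $v\in\cU$ and $D(t,v)<x+\ell+\ell^2$}.
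\end{equation}
On $Z$ we have $D(t_0,\cdot)\le x_0+2\ell$, so \eqref{eq:tail} gives $\Psi(u)\le K\ell^{-5n}\ip{\psi_u}{e_{t_0}^{[x_0+3\ell]}}^n$. By Lemma \ref{lem:rays}(ii) and shielding, $F\le K\ell^{10p-5n}\le\lambda$ outside $\cU$. Similarly $\Psi(u)\le K\ell^{-6n}\ip{\psi_u}{e_t^{[x+\ell+\ell^2]}}^n$. So $F(v)\approx0$ if $v\in\cU$ and $D(t,v)\ge x+\ell+\ell^2$.

\emph{Step 2: times on the side branches.} By Lemma \ref{lem:level}, \eqref{eq:ultra} and \eqref{eq:nearfar}, we have $\Phi(u)\le K$ whenever $D(t,u)\le x+2\ell$. Call $u\in Z$ \emph{fertile} if, for some integer $j\ge1$, the level $x'=D(u)+j\ell$ satisfies
\[
x'\le x-10\ell\qquad\text{and}\qquad\int_{\{x'\le D(u,w)\le x'+\ell\}}\gap(u,w)\,\pi_u(dw)\ge\frac{M\ell}{10}.
\]
Suppose that $u\in Z$ is not fertile. The times in $[u-L,u]$ contribute $\lesssim D(u)\gamma(u)$ to $\Phi(u)$. For the other $w\in Z$, we have $D(u,w)\lesssim x+\ell$ and
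\[
\gamma(w)\le(x-D(u,w))_++\gap(u,w).
\]
By Lemma \ref{lem:level}, these two terms contribute $\lesssim\gamma(u)^2/2$ and at most $M\gamma(u)/10+K\ell$, respectively. Hence, on all of $Z$,
\begin{equation}\label{eq:onZ}
\Phi\le x\gamma-\tfrac12\gamma^2+\tfrac M{10}\gamma+K\ell+K\one\{\text{fertile}\}.
\end{equation}

\emph{Step 3: an extremal time.} Let $V=\{v\in\cU:D(t,v)\le x-\ell^2\}$. For $v\in V$ and $u\in Z$, \eqref{eq:ultra} gives $D(v,u)\approx D(t,u)$, and \eqref{eq:nearfar} gives $u\notin[v-L,v]$. So
\[
\pi_v(Z)\lesssim\ell,\qquad\Phi(v)=\int_Z\gamma\,d\pi_v\le2\ell\qquad(v\in V).
\]
Choose $t_1\in V$ that maximizes, to within $\epsilon$, the function
\[
\Phi-\lambda h-\Pi,\qquad\text{where }\Pi(v)=\ell^{-2}\big(D(t,v)-x+3\ell^2\big)_+.
\]
Its value at $t\in V$ is at least $M\ell-K\ell^2>\epsilon$. Therefore
\begin{equation}\label{eq:t1}
\Phi(t_1)\ge M\ell-K\ell^2,\qquad h(t_1)\le2\ell^{-5},\qquad D(t,t_1)\le x-2\ell^2.
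\end{equation}

Apply \eqref{eq:restart} at $t_1$ with $s=t_1-L$. The function $\Psi$ vanishes on $[s,t_1]$, and $s>T_0$ because $F(t_1)>0$. By Proposition \ref{prop:local}(b), there is $v\in[t_1-L/2,t_1]$ such that
\[
F(t_1)\lesssim(1-q)\int_{T_0}^s\Sigma(v,u)F(u)\,du.
\]
By Proposition \ref{prop:local}(c) and \eqref{eq:tail}, $\ip{\psi_v}{e_{t_0}^{[x_0+3\ell]}}\ge c\ell^{10}$. So $v\in\cU$ by shielding. It follows that $y_v\approx y_{t_1}$, $v\in V$, and $\Phi(v)\lesssim\Phi(t_1)$. By Proposition \ref{prop:local}(b) at $v$, we may replace the upper limit $s$ by $v-L$. Also, \eqref{eq:boot} gives
\[
(1-q)\int_{[T_0,v-L]}\Sigma(v,u)\,du\lesssim(1-q)\big(z_*-1-\xi'(1)+\xi'(q)\big)=q.
\]
Writing $F\le\lambda+(F-\lambda)_+$ and using \eqref{eq:distant} and \eqref{eq:Sigma}, we obtain
\begin{equation}\label{eq:slow}
\Phi(t_1)\lesssim q\lambda h(v)+D(v)\int\frac{(\Phi(u)-\lambda h(u))_+}{D(v,u)^2}\,\pi_v(du).
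\end{equation}

\emph{Step 4: the maximum principle.} Let $\Phi_*=\Phi(t_1)-\lambda h(t_1)>0$. We split the integral in \eqref{eq:slow} into three parts.
\begin{itemize}
\item If $D(v,u)\le x-4\ell^2$, then $u\in V$ and $\Pi(u)\lesssim\Pi(t_1)$, by \eqref{eq:ultra}. So $\Phi(u)-\lambda h(u)\lesssim\Phi_*$. By Lemma \ref{lem:level}, these times contribute $\lesssim\Phi_*(1/D(v)-1/x)$.
\item The set $Z$ contributes $\lesssim x^{-2}\int_Z\Phi\,d\pi_v$.
\item At any other $u$ where the integrand is non-zero, $D(v,u)$ is within $4\ell^2$ of $x$ or of $x+\ell$, by \eqref{eq:distant} and \eqref{eq:ultra}. These times contribute at most $K\ell^2x^{-2}$.
\end{itemize}
Rearranging,
\[
x\Phi_*+(1-q)\lambda h(v)\frac{x^2}{D(v)}\le\int_Z\Phi\,d\pi_v+K\ell^2.
\]
If $D(v)\le(1-q)x$, the second term on the left is at least $x\lambda h(v)$. Otherwise $h(v)\le K/\ell$, and $x\lambda h(v)\le\ell^2$. In both cases,
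\[
x\Phi(t_1)\le\int_Z\Phi\,d\pi_v+K\ell^2.
\]
Insert \eqref{eq:onZ} and use $\int_Z\gamma^2\,d\pi_v\gtrsim\Phi(v)^2/\ell$. This gives
\[
x\big(\Phi(t_1)-\Phi(v)\big)+\frac{\Phi(v)^2}{2\ell}-\frac M{10}\Phi(v)\le K\pi_v\{\text{fertile}\}+K\ell^2.
\]
The left side is at least $cM^2\ell-K\ell^2$. If $\Phi(v)\ge M\ell/2$, this comes from the last two terms. Otherwise it comes from the first term, by \eqref{eq:t1} and the bound $M\lesssim x+\ell$. Since $M^2\ge\delta^4=\ell/\delta$, the fertile times have $\pi_v$-mass at least $2\ell^2$.

\emph{Step 5: the children.} As $n\ge2$, the times with $h(u)>\ell^{-4}$ have $\pi_v$-mass at most $Kh(v)\ell^8\le K\ell^3$. Each other fertile time gives an admissible pair with the first three required properties. Choose $c_1$ so that $\theta=\epsilon^{2c_1}$ exceeds the errors in \eqref{eq:ultra} and Lemma \ref{lem:level}. An interval of levels of length $2\theta$ has mass at most $3\theta$. So we can select $\ell^2/(3\theta)\ge\epsilon^{-c_1}$ such times whose levels $D(v,u)$ differ pairwise by more than $\theta$. If $D(v,u')>D(v,u)+\theta$, then \eqref{eq:ultra} forces $D(u,u')\gtrsim D(v,u')\gtrsim x$.
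\end{proof}

\section{Proof of the main theorems}\label{sec:end}

We first restate Proposition \ref{prop:side} in terms of $C$ and $R$.

\begin{lem}\label{lem:upper}
Let $f\ge0$ be continuous on $[0,1]$ with $f(0)=0$, and let $\theta>0$. If $T_0$ is large enough, depending on $f$ and $\theta$ but not on $T_1$, and \eqref{eq:boot} holds, then
\[
\int_{T_0}^tf(C(t,u))R(t,u)\,du\le\int_0^1fX+\theta\qquad\text{for all }t\in J.
\]
\end{lem}

\begin{proof}
Take $\delta$ small, $\epsilon=\delta^A$, and $T_0$ so large that all later times are quiet. Given $t\in J$, use the chart centered at $t$ with $D(t)=\delta^{1/4}$. Every admissible pair $(t,x)$ is then shielded. Summing Proposition \ref{prop:side} over levels gives
\[
\int_{\{D(t,\cdot)\le1\}}\gap(t,\cdot)\,d\pi_t\le K\delta.
\]
Put $\bar\pi=\pi_t/D(t)$, $U(u)=D(t,u)/D(t)$ and $Y(u)=D(u)/D(t)\lesssim U(u)$. Then
\begin{equation}\label{eq:UY}
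\int_{\{U\le\delta^{-1/4}\}}|U-Y|\,d\bar\pi\le K\sqrt\delta,\qquad\Big(\frac{C(t,u)}q\Big)^k\approx\frac Y{U^2},\qquad R(t,u)\,du=(1-q)Y^{-n/k}\,d\bar\pi.
\end{equation}

Fix $r>0$. For small $\delta$, the times $u\in[T_0,t-L]$ with $C(t,u)\ge r$ belong to $\cU$. On them, $U$ and $Y$ range over a compact subset of $(0,\infty)$ that does not depend on $\delta$. By Lemma \ref{lem:level}, the law of $U$ under $\bar\pi$ is dominated, as $\delta\to0$, by Lebesgue measure on $[1,\infty)$. So these times contribute at most
\[
(1-q)\int_1^\infty f(qU^{-1/k})U^{-n/k}\,dU+o(1)=m\int_0^qf+o(1).
\]
The times with $C(t,u)<r$ contribute at most $\sup_{[0,r]}f$, since $\chi(t,T_0)\le1$. By Proposition \ref{prop:local}(b), the interval $[t-L,t]$ contributes at most $\int_q^1f+o(1)$. Choose $r$ small, and then $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
From $\xi''(q)(1-q)^2=1$ one computes
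\begin{equation}\label{eq:ident}
\int_0^1X=n(1-q),\qquad z_*-\int_0^1\xi''X=\frac1{n(1-q)}>1,\qquad1+p\int_0^1\xi'X=z_*.
\end{equation}
Fix $T_0$ large. By Lemma \ref{lem:upper} with $f=\xi''$, and by \eqref{eq:forget}, whenever \eqref{eq:boot} holds on $[T_0,T_1]$ it holds there strictly. It holds for $T_1=T_0$, since $z\ge1$. By continuity it holds on $[T_0,\infty)$.

Let $\nu_t$ be the image of $R(t,u)\,du$ under $u\mapsto C(t,u)$. By \eqref{eq:forget}, the contribution of $[0,T_0]$ tends to zero. So the masses of the $\nu_t$ are bounded. By Lemma \ref{lem:upper}, every limit point $\nu$ is dominated by $X(r)\,dr$ on $(0,1]$. On the other hand,
\[
1+p\int\xi'\,d\nu=\lim_{t\to\infty}z(t)=1+p\int_0^1\xi'X,
\]
and $\xi'>0$ on $(0,1]$. Hence $\nu=X(r)\,dr$ on $(0,1]$.

It remains to rule out an atom at $0$. Since $\xi''(0)=0$, we now know that $z(v)-\int_0^v\Sigma(v,u)\,du\to1/(n(1-q))$. By \eqref{eq:one} with $s=0$, and \eqref{eq:forget}, we get $\chi(t,0)\to n(1-q)$. By \eqref{eq:ident}, this is the mass of $X(r)\,dr$.
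\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
The limit in Theorem \ref{thm:main} has no atoms. So we may fix $r>0$ and consider only the pairs with
\[
r\le C(t,u)\le C(t,v)-r\le q-2r.
\]
Use the chart in the proof of Lemma \ref{lem:upper}, with $\delta$ small and $t$ large. By \eqref{eq:forget} and Proposition \ref{prop:local}(b), such $u$ and $v$ lie in $\cU\cap[T_0,t-L]$. By \eqref{eq:nearfar}, they satisfy $|u-v|>L$, and so $C(u,v)\approx q\ip{e_u}{e_v}$. By \eqref{eq:ultra},
\[
\max(Y(u),Y(v))\lesssim D(u,v)/D(t)\lesssim\max(U(u),U(v)).
\]
By \eqref{eq:UY}, outside a set of times whose response tends to zero with $\delta$, both $U$ and $Y$ equal $(q/C(t,\cdot))^k+o(1)$. There,
\[
\ip{e_u}{e_v}^k=\frac{D(u)D(v)}{D(u,v)^2}=\Big(\frac{C(t,u)}{C(t,v)}\Big)^k+o(1).
\]
Let $t\to\infty$ and then $\delta\to0$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:entropy}]
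Condition on $H_N$. Let $f_u$ be the density of the law of $\sigma_u$ with respect to the Gibbs measure, which is proportional to $e^{H_N}$. The relative entropy $S_N(u)=\mathbb E\log f_u(\sigma_u)$ lies in $[0,2\sup|H_N|]$, and $-S_N'(u)=\mathbb E|\nabla\log f_u(\sigma_u)|^2$.

Fix $t$, and let $w(u,\sigma)=\mathbb E[\sigma_t\mid\sigma_u=\sigma]$, so that $|w|\le\sqrt N$. Let $I(u)=\mathbb E\sum_i\nabla w_i\cdot\nabla\sigma_i$, where the gradients are taken on the sphere and evaluated at $(u,\sigma_u)$. By It\^o's formula, and an integration by parts against the Gibbs measure,
\begin{gather*}
\frac d{du}\mathbb E[\sigma_t\cdot B_u]=\sqrt2\,I(u),\qquad\frac d{du}\mathbb E[\sigma_t\cdot\sigma_u]=I(u)-\mathbb E[w\cdot\nabla\log f_u],\\
\frac d{du}\mathbb EH_N(\sigma_u)=-\mathbb E[\nabla H_N\cdot\nabla\log f_u].
\end{gather*}
Integrate over $[s,t]$, average over $H_N$, and apply the Cauchy--Schwarz inequality. By the standard bound on the operator norm of a Gaussian tensor, $\sup|H_N|/N$ and $\sup|\nabla H_N|/\sqrt N$ are bounded in $L^2$. So \eqref{eq:limit} also holds in mean. By Helly's theorem, the averages of $S_N/N$ converge pointwise along a subsequence. Their limit is the required $S$.
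\end{proof}

\begin{proof}[Proof that \eqref{eq:clone} is a fixed point]
Take $s=0$, and let $\Sigma_0=\xi''(\sC)\sR=-\frac d{d\tau}\xi'(\sC)$. For a bounded function $f$ with bounded derivative, the double Laplace transform of $f(|u-u'|)-f(u+u')$ at $\lambda\ne\lambda'$ is
\[
\frac{2\big(\widehat{f'}(\lambda')-\widehat{f'}(\lambda)\big)}{\lambda'^2-\lambda^2}.
\]
Apply this to $f=\sC$ and to $f=\xi'(\sC)$. The equation $\Delta_0=\mathcal T_0\Delta_0$ becomes
\[
\widehat\sR(\lambda)-\widehat\sR(\lambda')=\widehat\sR(\lambda)\widehat\sR(\lambda')\big(\lambda'-\lambda+\widehat\Sigma_0(\lambda)-\widehat\Sigma_0(\lambda')\big).
\]
This holds because $1/\widehat\sR(\lambda)=\lambda+\hat z-\widehat\Sigma_0(\lambda)$, by \eqref{eq:stat}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBM} A. Barrat, R. Burioni and M. M\'ezard, Aging classification in glassy dynamics, \emph{J. Phys. A} 29 (1996).

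\bibitem{BLM} M. Bayati, M. Lelarge and A. Montanari, Universality in polytope phase transitions and message passing algorithms, \emph{Ann. Appl. Probab.} 25 (2015).

\bibitem{BDG1} G. Ben Arous, A. Dembo and A. Guionnet, Aging of spherical spin glasses, \emph{Probab. Theory Related Fields} 120 (2001).

\bibitem{BDG2} G. Ben Arous, A. Dembo and A. Guionnet, Cugliandolo--Kurchan equations for dynamics of spin-glasses, \emph{Probab. Theory Related Fields} 136 (2006).

\bibitem{BGJ} G. Ben Arous, R. Gheissari and A. Jagannath, Bounding flows for spherical spin glass dynamics, \emph{Comm. Math. Phys.} 373 (2020).

\bibitem{CHS} A. Crisanti, H. Horner and H.-J. Sommers, The spherical $p$-spin interaction spin-glass model: the dynamics, \emph{Z. Phys. B} 92 (1993).

\bibitem{CDK} L. F. Cugliandolo, D. S. Dean and J. Kurchan, Fluctuation-dissipation theorems and entropy production in relaxational systems, \emph{Phys. Rev. Lett.} 79 (1997).

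\bibitem{CK} L. F. Cugliandolo and J. Kurchan, Analytical solution of the off-equilibrium dynamics of a long-range spin-glass model, \emph{Phys. Rev. Lett.} 71 (1993).

\bibitem{CKP} L. F. Cugliandolo, J. Kurchan and L. Peliti, Energy flow, partial equilibration, and effective temperatures in systems with slow dynamics, \emph{Phys. Rev. E} 55 (1997).

\bibitem{DGM} A. Dembo, A. Guionnet and C. Mazza, Limiting dynamics for spherical models of spin glasses at high temperature, \emph{J. Stat. Phys.} (2007), arXiv:math/0609546.

\bibitem{DS} A. Dembo and E. Subag, Dynamics for spherical spin glasses: Gibbs distributed initial conditions, arXiv:2503.23342.

\bibitem{FFR} G. Folena, S. Franz and F. Ricci-Tersenghi, Rethinking mean-field glassy dynamics and its relation with the energy landscape: the surprising case of the spherical mixed $p$-spin model, \emph{Phys. Rev. X} 10 (2020).

\bibitem{FMPP} S. Franz, M. M\'ezard, G. Parisi and L. Peliti, Measuring equilibrium properties in aging systems, \emph{Phys. Rev. Lett.} 81 (1998).

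\bibitem{GS} W. G\"otze and L. Sj\"ogren, General properties of certain non-linear integro-differential equations, \emph{J. Math. Anal. Appl.} 195 (1995).

\bibitem{GM} A. Guionnet and C. Mazza, Long time behaviour of the solution to non-linear Kraichnan equations, \emph{Probab. Theory Related Fields} 131 (2005).

\bibitem{HS} B. Huang and M. Sellke, Tight Lipschitz hardness for optimizing mean field spin glasses, \emph{Comm. Pure Appl. Math.} 78 (2025).

\bibitem{JT} A. Jagannath and I. Tobasco, Bounding the complexity of replica symmetry breaking for spherical spin glasses, arXiv preprint (July 2016).

\bibitem{LCLR} J. Lang, V. Citro, L. Leuzzi and F. Ricci-Tersenghi, Aging phase diagram and exact asymptotic energies of mixed spherical spin glasses, arXiv:2608.20623.

\bibitem{Sel} M. Sellke, The threshold energy of low temperature Langevin dynamics for pure spherical spin glasses, \emph{Comm. Pure Appl. Math.} 77 (2024), arXiv:2305.07956.

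\bibitem{Sub} E. Subag, Following the ground states of full-RSB spherical spin glasses, \emph{Comm. Pure Appl. Math.} 74 (2021).

\end{thebibliography}

\end{document}
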